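# The computational price of variable selection in the Gaussian setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Gaussian linear model $Y=X\beta+\varepsilon$ when $\beta$ has $k$ non-zero coordinates and the design is only assumed to be normalized. An exhaustive search finds a model with risk of order $\sigma^2k\log p$, whereas greedy and $\ell_1$ methods only guarantee the slow rate $\sigma|\beta|_1\sqrt{n\log p}$. We prove that, up to logarithmic factors, the slow rate is optimal among polynomial-time variable selection procedures. This holds however many variables they select and however many of them are combined. The only hypothesis is a standard worst-case assumption on the clique problem, which follows from the randomized Exponential Time Hypothesis.

The result comes from a computational threshold that applies to all estimators of $\beta$. Linear programming recovers $\beta$ when the smallest $s$-sparse eigenvalue of the design exceeds $4k/s$ for one value of $s$. In contrast, no polynomial-time algorithm recovers $\beta$ on all designs for which this eigenvalue is at least $1/s$, up to logarithmic factors, for every $s\le n^{1-\gamma}$. As an application, we prove the conjecture of Axiotis and Sviridenko on sparse least squares under the same assumption. It was previously known under a small-set expansion hypothesis.

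## 1. Introduction

### 1.1. The setting and the question

We observe
$$Y=f+\varepsilon,\qquad f=X\beta,$$
where $\varepsilon\sim\mathcal N(0,\sigma^2I_n)$ and $X$ is a known $n\times p$ matrix whose columns satisfy $\|X_j\|^2\le n$. We write $\|\cdot\|$ for the Euclidean norm, $|\cdot|_1$ for the $\ell_1$ norm and $|\cdot|_0$ for the number of non-zero coordinates.

For $m\subset\{1,\dots,p\}$, let $\Pi_m$ be the orthogonal projection onto the span of the columns indexed by $m$. The quality of the model $m$ is measured by
$$R(m)=\|f-\Pi_mf\|^2+\sigma^2|m|.$$
When these columns are linearly independent, $R(m)$ is the risk of the least-squares estimator on $m$. Variable selection consists in finding, from $Y$, a model $\widehat m$ for which $R(\widehat m)$ is small.

Assume that $|\beta|_0\le k$ and $|\beta|_1\le r$. Two bounds are available without further conditions on $X$. A search through all the models of size $k$ achieves
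$$\mathbb E[R(\widehat m)]\le C\sigma^2k\log p.\tag{1}$$
A greedy algorithm achieves, in polynomial time,
$$\mathbb E[R(\widehat m)]\le C\big(\sigma r\sqrt{n\log p}+\sigma^2\big).\tag{2}$$
For $r=\sigma$ and small $k$, these bounds differ by a factor of about $\sqrt n$. We determine which of the two describes what can be computed.

### 1.2. The motivation

This question arises in several forms.

**Example 1 (Mixing procedures).** Since an exhaustive search is out of reach, Baraud, Giraud and Huet (2010) propose to run many fast procedures, with many tuning parameters, and to select among the resulting models $\widehat m(\lambda)$. Their Corollary 3 bounds the risk of the final estimator by a constant times
$$\inf_\lambda\ \mathbb E\Big[\|f-\widehat f_\lambda\|^2+\sigma^2\log(p)\dim S_{\widehat m(\lambda)}\Big],\tag{3}$$
where $\widehat f_\lambda$ belongs to the span $S_{\widehat m(\lambda)}$ of the selected columns. Adding procedures can only decrease (3). One would like to know whether some tractable collection brings it down to (1).

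**Example 2 (Conditions on the design).** Define the sparse eigenvalues
$$\phi(s)=\min\Big\{\frac{\|Xu\|^2}{n\|u\|^2}:\ 1\le|u|_0\le s\Big\}.$$
An exhaustive search estimates $\beta$ well as soon as $\phi(2k)$ is not too small. The analysis of the Lasso requires more, for instance that $s\phi(s)/k$ be large for some $s$. This extra requirement might be a weakness of $\ell_1$ methods, or it might be shared by all fast algorithms.

**Example 3 (Trading accuracy for sparsity).** With $s$ variables, greedy algorithms reach a squared bias of order $r^2n/s$. If $f$ is exactly represented by $k\ll s$ variables, one might hope to do much better.

### 1.3. A look at the literature

Bounds of type (1) can be found in Birgé and Massart (2001) and Raskutti, Wainwright and Yu (2011), and bounds of type (2) in Barron *et al.* (2008). For conditions under which the Lasso reaches a fast rate, see Bickel, Ritov and Tsybakov (2009) and Meinshausen and Yu (2009). Foygel and Srebro (2011) asked whether the slow rate can be improved without such conditions. Negative answers are known for the Lasso (Dalalyan, Hebiri and Lederer, 2017) and for local minimizers of criteria with separable penalties (Zhang, Wainwright and Jordan, 2017).

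Lower bounds for general algorithms start with Natarajan (1995). Zhang, Wainwright and Jordan (2014) and Gupte, Vafa and Vaikuntanathan (2024) treat estimators that select at most $k$ variables. Foster, Karloff and Thaler (2015) allow $k\,2^{(\log p)^{1-\delta}}$ variables. This factor is smaller than any power of $p$, whereas the models that achieve (2) have about $\sqrt n$ variables when $r=\sigma$. Lin, Mirrokni and Woodruff (2026) show that the number of variables must grow almost linearly with a restricted condition number, as conjectured by Axiotis and Sviridenko (2021). They assume a randomized exact-volume version of the Small-Set Expansion Hypothesis.

A related line of work, going back to Arora *et al.* (1997), concerns *exact* sparse linear relations. NP-hardness within a factor $n^{1-\delta}$ is now known for the binary nearest codeword problem (Song, 2026) and for the minimum distance of codes over any field (Hair and Sahai, 2026). For parameterized versions, see Bhattacharyya *et al.* (2021), Li, Lin and Liu (2024) and Gupta, Lin and Zheng (2026). We claim no novelty for the hardness of exact problems as such. By itself, hardness of an exact real system gives only an exponentially small lower bound on the residual. A statistical rate depends on the precise order of that residual.

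### 1.4. What is new here?

We construct hard regression problems in which the true model has polylogarithmic size and the design satisfies a stability inequality of the optimal order, for all model sizes up to $n^{1-\gamma}$. This answers the three questions above, up to logarithmic factors:

- no tractable collection of procedures improves on (2);
- the eigenvalue condition of Example 2 cannot be relaxed by any polynomial-time estimator;
- the rate $r^2n/s$ of greedy algorithms is optimal.

The construction also gives the conjecture of Axiotis and Sviridenko without a small-set expansion hypothesis.

Several ingredients are borrowed. Encoding a witness by local tables with linear consistency constraints is classical (Arora *et al.*, 1997). We use the lossless expanders of Guruswami, Umans and Vadhan (2009), whose linearity in characteristic two was observed by Cheraghchi (2009). The passage from expansion to $\ell_1$ estimates is due to Berinde *et al.* (2008), and the isolation of a witness to Valiant and Vazirani (1986). Our contribution is the way the tables are tied together by an additive hash of the witness, and the resulting inequality, Lemma 2.

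Our results are conditional and concern worst-case designs. They apply to all estimators of $\beta$ and to all procedures that select variables. They say nothing about estimators of $f$ that are not built on a selected model; on our instances, $f$ itself is easy to estimate. For that different problem, see Kelner *et al.* (2024) and Buhai, Ding and Tiegel (2024).

Section 2 presents the main result. Sections 3 and 4 apply it to variable selection and to sparse least squares. The proofs are gathered in Section 5.

## 2. The framework and the main result

### 2.1. The framework

Algorithms may be randomized, and polynomial time refers to the bit length of the input. In the lower bounds, $X$ has integer entries, $\sigma=1$ is known, and $Y$ is supplied with $n$ binary digits after the point. Any other polynomial precision would do. Given a rational mean $f$, the rounded vector $Y$ can be simulated in polynomial time up to a total variation error $1/n$.

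We make the following assumption.

**Assumption 1.** *For every $c>0$ there is an integer $\ell\ge2$ such that no randomized algorithm decides, in time $O(N^c)$ and with error probability at most $1/3$, whether a graph with $N$ vertices contains a clique with $\ell$ vertices.*

This is the conjecture $\mathrm{FPT}\ne\mathrm W[1]$, in the form that allows randomization and a different algorithm for each $\ell$. It follows from the randomized Exponential Time Hypothesis by the usual reduction from 3-SAT to the clique problem (see Chen *et al.*, 2006).

### 2.2. The main result

**Theorem 1.** *Suppose that Assumption 1 holds. Let $\gamma\in(0,1)$ and let $\mathcal A$ be a polynomial-time algorithm. There is a constant $B$ such that the following holds for infinitely many $n$, with $L=(\log n)^B$.*

*There exist an integer $n\times p$ matrix $X$, with $p\le n$, and a vector $\beta\in\{0,1\}^p$, with $1\le k=|\beta|_0\le L$, such that:*

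*(i) $\|X_j\|^2\le n$ for all $j$, and $\|X\|_{\rm op}^2\le n^{1+\gamma}$;*

*(ii) for all $1\le s\le n^{1-\gamma}$ and all $u\in\mathbb R^p$ with $|u|_0\le s$,*
$$\|Xu\|^2\ \ge\ \frac{n}{Ls}\,|u|_1^2;\tag{4}$$

*(iii) on input $(X,X\beta,k)$, the algorithm $\mathcal A$ returns $\beta$ with probability at most $1/n$.*

Inequality (4) implies
$$s\,\phi(s)\ge 1/L\qquad\text{for all }s\le n^{1-\gamma}.\tag{5}$$
Thus $\beta$ is identifiable, in a stable way, even among models that are nearly as large as the sample. The obstacle to its estimation is purely computational.

**Corollary 1.** *Suppose that Assumption 1 holds, let $\sigma=1$ and let $\widehat\beta$ be a polynomial-time estimator. For some $B$ and infinitely many $n$, there are $X$ and $\beta$ as in Theorem 1 (i)–(ii) for which*
$$\mathbb P\big(\max_j|\widehat\beta_j-\beta_j|<1/2\big)\le 2/n.$$
*On the same instances, the least-squares estimator $\widetilde\beta$ over $k$-sparse vectors satisfies $\mathbb E|\widetilde\beta-\beta|_1^2\le CL^3(\log n)/n$.*

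In the other direction, we recall a version of the transfer principle of Oliveira (2016) and Lecué and Mendelson (2017).

**Proposition 1.** *If $\|X_j\|^2\le n$ for all $j$, then for all integers $s\ge1$ and all $u\in\mathbb R^p$,*
$$\frac{\|Xu\|^2}{n}\ge\phi(s)\|u\|^2-\frac{|u|_1^2}{s}.$$
*In particular, if $s\phi(s)>4k$ for some $s$, every $k$-sparse vector $\beta$ is the unique minimizer of $|x|_1$ subject to $Xx=X\beta$.*

The sufficient condition $s\phi(s)>4k$ and the condition (5) differ by a polylogarithmic factor only. Consider, for example, the designs with $\phi(s)\ge s^{-\alpha}/L$ for all $s\le\sqrt n$, together with $k\le L$. If $\alpha<1$, linear programming recovers $\beta$ for large $n$, whatever $B$. If $\alpha\ge1$, every polynomial-time algorithm fails for some $B$.

Let us describe the idea of the proof of Theorem 1. The coordinates of $\beta$ form polylogarithmically many tables. Each table records at most two vertices of a hidden clique, together with a hash of the other vertices. Each vertex is hashed with its own seed, so a table that records a vertex does not depend on the seed of that vertex. Averaging over this seed shows that, in any sparse near-solution, the hash essentially determines the vertex. This gives an inequality between $\ell_1$ norms, and the Cauchy–Schwarz inequality turns it into (4) with exactly the factor $1/s$.

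## 3. Variable selection

To cover Example 1, we let a procedure return a whole list $\widehat{\mathcal M}$ of models, and we judge it by the best model in the list. The procedure is told the sparsity $k$ and the $\ell_1$ norm $r$ of the parameter.

**Theorem 2.** *Suppose that Assumption 1 holds and let $\sigma=1$. Let $\gamma\in(0,1)$, and consider a polynomial-time procedure that maps $(X,Y,k,r)$ to a list $\widehat{\mathcal M}$ of models. There is a constant $B$ such that, for infinitely many $n$ and with $L=(\log n)^B$, there exist a design $X$ with $p\le n$ and $\max_j\|X_j\|^2\le n$, and a set $m^*$ of size $k\le L$, with the following property.*

*Let $r\in[n^{-1/2},n^{1/2}]$ be a power of two and let $\beta=(r/k)\mathbf 1_{m^*}$. With probability at least $1-2/n$, every $m\in\widehat{\mathcal M}$ with $|m|\le n^{1-\gamma}$ satisfies*
$$\|f-\Pi_mf\|^2\ \ge\ \frac{r^2n}{L\,(1+|m|)},\tag{6}$$
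*and moreover*
$$\min_{m\in\widehat{\mathcal M}}R(m)\ \ge\ \min\Big\{\frac{r\sqrt n}{L},\ n^{1-\gamma}\Big\}.\tag{7}$$

These bounds are matched by a classical algorithm.

**Proposition 2.** *Assume that $\max_j\|X_j\|^2\le n$ and $|\beta|_1\le r$. After $s\ge1$ steps, the algorithm of Frank and Wolfe (1956) on the $\ell_1$ ball of radius $r$ yields a model $\widehat m$ with $|\widehat m|\le s$ and*
$$\mathbb E\|f-\Pi_{\widehat m}f\|^2\le\frac{16r^2n}{s}+4\sigma r\sqrt{2n\log(2p)}.$$

The choice $s=\lceil r\sqrt n/\sigma\rceil$ gives (2). Hence, for $n^{-1/2}\le r/\sigma\le n^{1/2-\gamma}$, the best worst-case value of $R$ attainable in polynomial time is $\sigma r\sqrt n$, up to logarithmic factors. This is the rate that Proposition 2 guarantees on the whole $\ell_1$ ball. Knowing that $\beta$ has only polylogarithmically many non-zero coordinates brings no further gain, although it would reduce the risk of an exhaustive search to a power of $\log n$.

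Inequality (6) answers the question of Example 3. It also rules out screening: with high probability, no model in the list with at most $n^{1-\gamma}$ variables contains $m^*$.

Let us return to Example 1. Linearly dependent columns can be removed from a model in polynomial time, so we may assume that $|m|=\dim S_m$. Then (3) is at least $\mathbb E[\min_\lambda R(\widehat m(\lambda))]$. For $r=\sigma$ and any collection computable in polynomial time, it is therefore at least $\sigma^2\sqrt n/(2L)$ on some instances with $k\le L$. The selection step of Baraud, Giraud and Huet is not the cause of this loss: no good model can be produced for it to select.

## 4. Sparse least squares

For a matrix $M$ of full column rank, let $\kappa(M)$ be the ratio of the extreme eigenvalues of $M^\top M$. Axiotis and Sviridenko (2021) give an algorithm that fits a vector as well as the best $k$ columns do, up to a prescribed accuracy, with $O(k\kappa)$ columns. They conjecture that the exponent of $\kappa$ cannot be lowered. Their statement involves restricted condition numbers, which are at most $\kappa(M)$, so the following result implies it.

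**Theorem 3.** *Suppose that Assumption 1 holds, and let $\nu\in(0,1)$ and $C\ge1$. There is no polynomial-time algorithm which, given an integer matrix $M$ of full column rank, an integer vector $b$ and an integer $k$, returns with probability at least $2/3$ a vector $x$ such that*
$$\|Mx-b\|^2\le\min_{|x'|_0\le k}\|Mx'-b\|^2+1\qquad\text{and}\qquad|x|_0\le C\,k\,\kappa(M)^{1-\nu}.$$

## 5. Proofs

We write $[N]=\{1,\dots,N\}$. In Sections 5.1 and 5.2, the integers $a\ge1$ and $\ell\ge2$ are fixed, $N$ is large enough in terms of $a$ and $\ell$, and $\eta=1/\log_2N$.

### 5.1. An additive family of hash functions

**Lemma 1.** *In randomized time $N^{O(a)}$, one can construct a finite vector space $\mathbb G$ over $\mathbb F_2$ and maps $H_1,\dots,H_D:[N]\to\mathbb G$, with*
$$\log_2N\le D\le(\log_2N)^{5(a+1)},\qquad|\mathbb G|\le16D^2N^{a+1},$$
*such that the following holds with probability at least $1/2$. For every $T\subset[N]\times\mathbb G$ with $|T|\le2N^a$,*
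$$\frac1D\sum_{y=1}^D\big|\{z+H_y(v):(v,z)\in T\}\big|\ \ge\ (1-\eta)|T|.\tag{8}$$

*Proof.* We use Theorem 3.3 of Guruswami, Umans and Vadhan (2009), which reads as follows. Let $Q$ be an irreducible polynomial of degree $d$ over $\mathbb F_q$, let $\mathcal P$ be the space of polynomials of degree less than $d$, and let $h\ge2$ and $\mu\ge1$ be integers. For $y\in\mathbb F_q$ and $P\in\mathcal P$, put
$$C_y(P)=\Big(\big(P^{h^i}\bmod Q\big)(y)\Big)_{0\le i<\mu}\in\mathbb F_q^\mu.$$
Then every $T\subset\mathcal P$ with $|T|\le h^\mu$ satisfies
$$\sum_{y\in\mathbb F_q}|C_y(T)|\ge\big(q-(d-1)(h-1)\mu\big)|T|.\tag{9}$$

Let $\theta$ be the power of two in $[(\log_2N)^4,2(\log_2N)^4)$. Set $h=\theta^a$ and $D=q=\theta^{a+1}$. Since $h$ and $q$ are powers of two, each $C_y$ is $\mathbb F_2$-linear. Let $\mu$ be the smallest integer with $h^\mu\ge2N^a$, so that
$$q^\mu=(h^\mu)^{1+1/a}\le4qN^{a+1}.$$
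Let $\mathbb G$ be an $\mathbb F_2$-space of cardinality $4q^{\mu+1}$. Embed $[N]$ in an $\mathbb F_2$-space $\mathbb V$ with $|\mathbb V|<2N$, and let $d$ be the smallest integer with $q^d\ge4|\mathbb V||\mathbb G|$. Both $d$ and $\mu$ are $O(a\log N)$, so
$$(d-1)(h-1)\mu/q\le d\mu/\theta\le\eta.$$

Draw a uniform $\mathbb F_2$-linear map $\iota:\mathbb V\times\mathbb G\to\mathcal P$. It fails to be injective with probability at most $|\mathbb V||\mathbb G|/q^d\le1/4$. For each $y$, the map $z\mapsto C_y(\iota(0,z))$ is a uniform linear map from $\mathbb G$ to $C_y(\mathcal P)$. By a union bound over the non-zero linear forms on $C_y(\mathcal P)$, it fails to be onto with probability at most $q^\mu/|\mathbb G|=1/(4q)$.

With probability at least $1/2$, therefore, $\iota$ is injective and all these $q$ maps are onto. On this event, choose $H_y(v)\in\mathbb G$ such that $C_y(\iota(0,H_y(v)))=C_y(\iota(v,0))$. Outside it, choose $H_y$ arbitrarily. By linearity,
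$$C_y(\iota(v,z))=C_y\big(\iota(0,z+H_y(v))\big),$$
which is a function of $z+H_y(v)$. So (8) follows from (9) applied to $\iota(T)$.

All the sets involved have cardinality $N^{O(a)}$, so $Q$ and the maps $H_y$ can be found by enumeration. ∎

### 5.2. A stable linear system

Fix maps $H_y$ satisfying (8). Consider sets $V_1,\dots,V_\ell\subset[N]$ and $E_{ij}\subset V_i\times V_j$ for $i<j$. A *clique* is a tuple $v\in\prod_iV_i$ such that $(v_i,v_j)\in E_{ij}$ for all $i<j$. Set $\Omega_{\{i\}}=V_i$ and $\Omega_{\{i,j\}}=E_{ij}$, and let $\Omega_\emptyset$ be a singleton. Below, $I$ and $J$ always denote subsets of $[\ell]$ with at most two elements. There are at most $\ell^2$ of them.

**The columns.** A *table* is a pair $(I,\tau)$ with $\tau\in[D]^{[\ell]\setminus I}$. Its *cells* are the pairs $(\omega,z)\in\Omega_I\times\mathbb G$. The number $k_0$ of tables is at most $2D^\ell$. We define a matrix $A$ with one column for each cell of each table, and we denote the coordinates of a vector $u$ by $u_{I,\tau}(\omega,z)$.

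**The rows.** There is one block of rows for each table $(J,\tau)$, each $i\in J$ and each $y\in[D]$. Put $I=J\setminus\{i\}$, and extend $\tau$ to $\tau'$ by $\tau'_i=y$. The coordinates of $Au$ in this block are
$$u_{I,\tau'}(\omega',z)-\sum_{\omega\in\Omega_J:\ \omega_I=\omega'}u_{J,\tau}\big(\omega,z+H_y(\omega_i)\big),\qquad(\omega',z)\in\Omega_I\times\mathbb G.\tag{10}$$

The entries of $A$ belong to $\{0,1,-1\}$. Each row has at most $N+1$ non-zero entries, and each column has at most $2D+\ell\le3D$. The numbers of rows and columns are at most $4D^{\ell+1}N^2|\mathbb G|\le N^{a+4}$.

**Exact solutions.** Assume from now on that there is exactly one clique $v^*$. For $g:\mathbb G\to\mathbb R$, define the vector $w^g$ by
$$w^g_{I,\tau}(\omega,z)=\mathbf 1\{\omega=v^*_I\}\ g\Big(z+\sum_{l\notin I}H_{\tau_l}(v^*_l)\Big).$$
Substitution in (10) shows that $Aw^g=0$. The restriction of $w^g$ to any table has $\ell_1$ norm $|g|_1$.

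Let $t^\circ=(1,\dots,1)\in[D]^\ell$. The following lemma is the core of the paper.

**Lemma 2.** *If $|u|_0\le N^a$ and $u$ vanishes on the table $(\emptyset,t^\circ)$, then*
$$|u|_1\le D^{2\ell+1}\,|Au|_1.$$

*Proof.* For $t\in[D]^\ell$, write $u_{I,t}$ for the restriction of $u$ to the table $(I,(t_l)_{l\notin I})$. Expectations below are over a uniform $t$. We use the norm
$$S(u)=\mathbb E\sum_I|u_{I,t}|_1,\qquad\text{which satisfies}\quad|u|_1\le D^\ell S(u).$$
In Steps 1 to 3, $u$ is any vector with at most $2N^a$ non-zero coordinates in each table.

*Step 1: the defects are small on average.* For $t\in[D]^\ell$ and $z\in\mathbb G$, define arrays $U_I$, indexed by $\prod_{i\in I}V_i$, by
$$U_I(\omega)=u_{I,t}\Big(\omega,\ z+\sum_{i\in I}H_{t_i}(\omega_i)\Big)$$
for $\omega\in\Omega_I$, and $U_I(\omega)=0$ otherwise. In particular $U_\emptyset$ is a real number. For $i\in J$, let $\Sigma_iU_J$ be the array obtained by summing $U_J$ over the coordinate $\omega_i$, and let $\max_i|U_J|$ be the array obtained by maximizing $|U_J|$ over it. Put
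$$\rho_{J,i}=\big|U_{J\setminus\{i\}}-\Sigma_iU_J\big|_1,\qquad x_{J,i}=|U_J|_1-\big|\max\nolimits_i|U_J|\big|_1,$$
$$\delta(t,z)=\sum_J\sum_{i\in J}(\rho_{J,i}+x_{J,i}),\qquad\delta(t)=\sum_{z\in\mathbb G}\delta(t,z).$$
We claim that
$$\mathbb E\,\delta(t)\le|Au|_1+2\eta\,S(u).\tag{11}$$

For fixed $t$, the sum $\sum_z\rho_{J,i}$ is the $\ell_1$ norm of one block (10) of $Au$, namely the block with $\tau=(t_l)_{l\notin J}$ and $y=t_i$. Distinct pairs $(J,i)$ give distinct blocks. So the terms $\rho_{J,i}$ contribute at most $|Au|_1$ to $\delta(t)$.

For the other terms, let $T_\lambda$ be the set of cells on which $|u_{J,t}|>\lambda$, and let
$$\psi_y(\omega,z)=\big(\omega_{J\setminus\{i\}},\,z+H_y(\omega_i)\big).$$
The groups of cells over which the maximum in $x_{J,i}$ is taken, as $z$ varies, are exactly the fibers of $\psi_{t_i}$. Hence
$$\sum_zx_{J,i}=\int_0^\infty\big(|T_\lambda|-|\psi_{t_i}(T_\lambda)|\big)\,d\lambda.$$
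Since $i\in J$, the table $u_{J,t}$ and the sets $T_\lambda$ do not depend on $t_i$. We apply (8) to each slice of $T_\lambda$ on which $\omega_{J\setminus\{i\}}$ is constant. The average of the integral over $t_i$ is then at most
$$\eta\int_0^\infty|T_\lambda|\,d\lambda=\eta\,|u_{J,t}|_1.$$
Summing over $(J,i)$ proves (11).

*Step 2: each value of the hash points to the clique.* Fix $(t,z)$ and write $\delta=\delta(t,z)$. For each $i$, let $\hat v_i$ maximize $|U_{\{i\}}|$. The $\ell_1$ mass of $U_{\{i\}}$ outside $\hat v_i$ equals $x_{\{i\},i}\le\delta$.

Every real vector $\xi$ satisfies
$$|\xi|_1\le\Big|\sum_l\xi_l\Big|+2\big(|\xi|_1-\max_l|\xi_l|\big).$$
Let $J=\{i,j\}$. We apply this inequality to each slice of $U_J$ on which $\omega_j$ is fixed and differs from $\hat v_j$. The mass of $U_J$ on $\{\omega_j\ne\hat v_j\}$ is then at most
$$x_{\{j\},j}+\rho_{J,i}+2x_{J,i}\le2\delta.$$
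The same holds with $i$ and $j$ exchanged, so the mass of $U_J$ outside $\hat v_J$ is at most $4\delta$.

Furthermore, the sum of the entries of $U_{\{j\}}$ differs from $U_\emptyset$ by $\rho_{\{j\},j}$. The sum of the entries of $U_J$ differs from $U_\emptyset$ by at most $\rho_{\{j\},j}+\rho_{J,i}\le\delta$. Consequently, for every $I$,
$$\big|U_I-U_\emptyset\mathbf 1_{\hat v_I}\big|_1\le9\delta.\tag{12}$$

If $\hat v\ne v^*$, then $\hat v$ is not a clique, so $\hat v_J\notin\Omega_J$ for some pair $J$. For this pair $U_J(\hat v_J)=0$, and (12) gives $|U_\emptyset|\le9\delta$. In all cases, therefore,
$$\big|U_I-U_\emptyset\mathbf 1_{v^*_I}\big|_1\le27\,\delta(t,z)\qquad\text{for every }I.$$

Define
$$g_t(c)=u_{\emptyset,t}\Big(c+\sum_{l=1}^\ell H_{t_l}(v^*_l)\Big).$$
Since $\mathbb G$ has characteristic two, the arrays associated with $w^{g_t}$ at $(t,z)$ are $U_\emptyset\mathbf 1_{v^*_I}$. Summing over $z$, we obtain
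$$\big|u_{I,t}-w^{g_t}_{I,t}\big|_1\le27\,\delta(t)\qquad\text{for all }I\text{ and }t.\tag{13}$$

*Step 3: the seeds agree with one another.* If $t$ and $t'$ differ only in their $i$-th coordinate, they define the same table for $I=\{i\}$. By (13),
$$|g_t-g_{t'}|_1\le27\big(\delta(t)+\delta(t')\big).$$
Now let $t$ and $t'$ be independent and uniform, and pass from one to the other by changing one coordinate at a time. Each intermediate tuple is uniform, so $\mathbb E|g_t-g_{t'}|_1\le54\,\ell\,\mathbb E\delta(t)$. We can thus fix $t'$ so that $g=g_{t'}$ satisfies
$$\mathbb E|g_t-g|_1\le54\,\ell\,\mathbb E\delta(t).$$
Together with (13) and (11), this gives
$$S(u-w^g)\le\ell^2(27+54\ell)\,\mathbb E\delta(t)\le81\ell^3\big(|Au|_1+2\eta\,S(u)\big).\tag{14}$$

*Step 4: conclusion.* Let $u$ be as in the statement. As $c$ ranges over $\mathbb G$, the vectors $w^{\mathbf 1_c}$ have disjoint supports. Let $\mathcal C$ be the set of those $c$ for which this support meets the support of $u$. Then $|\mathcal C|\le N^a$.

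Let $g_0$ minimize $S(u-w^{g})$ among the functions $g$ supported in $\mathcal C$, and put $u'=u-w^{g_0}$. Each table of $u'$ has at most $2N^a$ non-zero coordinates, and $Au'=Au$. So Step 3 applies to $u'$.

The function $g$ that it provides is supported in $\mathcal C$. Indeed, $g(c)\ne0$ means that $u'$ is non-zero at a cell in the support of $w^{\mathbf 1_c}$, and that cell belongs to the support of $u$ or of $w^{g_0}$. By the minimality of $g_0$ and (14),
$$S(u')\le S(u'-w^g)\le81\ell^3\big(|Au|_1+2\eta\,S(u')\big).$$
For large $N$ we have $162\ell^3\eta\le1/2$, hence
$$|u'|_1\le D^\ell S(u')\le162\,\ell^3D^\ell\,|Au|_1.$$

Finally, $u$ vanishes on the table $(\emptyset,t^\circ)$, so the restriction of $u'$ to this table has $\ell_1$ norm $|g_0|_1$. Thus $|g_0|_1\le|u'|_1$, and
$$|u|_1\le|u'|_1+k_0|g_0|_1\le3D^\ell|u'|_1\le486\,\ell^3D^{2\ell}|Au|_1\le D^{2\ell+1}|Au|_1.\qquad∎$$

### 5.3. Proof of Theorem 1

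Let $a=\lceil4/\gamma\rceil$ and $n=N^{a+4}$. Then $n^{1-\gamma}\le N^a$ and, for large $N$, $N+1\le n^\gamma$.

*The regression problem.* Let $A_0$ be the matrix $A$ without the columns of the table $(\emptyset,t^\circ)$, padded with zero rows so as to have $n$ rows. Let $A_\star$ be the removed column that corresponds to $z=0$, padded in the same way. Put
$$c_n=\big\lfloor\sqrt{n/(3D)}\big\rfloor,\qquad X=c_nA_0,\qquad f=-c_nA_\star,\qquad k=k_0-1.$$
These objects can be computed without knowing any clique.

Suppose that (8) holds and that there is exactly one clique $v^*$. Let $g$ be the indicator of the point $\sum_lH_1(v^*_l)$. The vector $w^g$ has a single entry equal to 1 in each table, and in the table $(\emptyset,t^\circ)$ this entry is at $z=0$. Let $\beta$ be $w^g$ with this table removed. Then
$$\beta\in\{0,1\}^p,\qquad|\beta|_0=k,\qquad X\beta=f.$$
The clique can be read from the tables of $\beta$ with $|I|=1$.

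The bounds on the rows and columns of $A$ give $\|X_j\|^2\le3Dc_n^2\le n$ and
$$\|X\|^2_{\rm op}\le3D(N+1)c_n^2\le n^{1+\gamma}.$$
If $|u|_0\le s\le N^a$, then $A_0u$ has at most $3Ds$ non-zero coordinates. By Lemma 2, the Cauchy–Schwarz inequality and $c_n^2\ge n/(12D)$,
$$|u|_1^2\le D^{4\ell+2}\cdot3Ds\,\|A_0u\|^2\le36D^{4\ell+4}\,\frac sn\,\|Xu\|^2.$$
Hence (i), (ii) and $k\le L$ hold with $B=5(a+1)(4\ell+5)$, for large $N$.

*Isolating a clique.* Given a graph on $[N]$, start with $V_i=[N]$ and let $E_{ij}$ be the set of ordered pairs of adjacent vertices. For $i=1,\dots,\ell$ in turn, draw $e_i$ uniformly in $\{0,\dots,\lceil\log_2N\rceil\}$ and keep each element of $V_i$ independently with probability $2^{-e_i}$.

Suppose that, just before step $i$, exactly $\mu\ge1$ elements of $V_i$ belong to a remaining clique. If $e_i=\lceil\log_2\mu\rceil$, exactly one of them is kept with probability
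$$\mu2^{-e_i}(1-2^{-e_i})^{\mu-1}\ge\frac1{2e}\ge\frac16.$$
So, if the graph has a clique with $\ell$ vertices, exactly one clique remains at the end with probability at least $(12+6\log_2N)^{-\ell}$. This is at least $2/N$ for large $N$.

*The reduction.* Consider the following trial:

1. Draw the maps $H_y$ of Lemma 1 and perform the isolation.
2. Construct $(X,f,k)$ and run $\mathcal A$ on it.
3. Read a tuple of vertices from the output, and check whether it is a clique of the original graph.

We repeat the trial $2nN$ times and answer yes if a clique has been found. For every fixed $\ell$, the total time is $O(N^c)$, where $c$ depends on $a$ and $\mathcal A$ but not on $\ell$. Let $\ell$ be the integer that Assumption 1 associates with this $c$, and let $B$ be as above.

Suppose that the conclusion of the theorem holds for only finitely many $n$. For large $N$, the algorithm $\mathcal A$ then succeeds with probability larger than $1/n$ whenever (8) holds and the clique is unique. If the graph has a clique with $\ell$ vertices, each trial finds one with probability at least
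$$\frac12\cdot\frac2N\cdot\frac1n=\frac1{nN}.$$
We therefore answer yes with probability at least $1-e^{-2}>2/3$. If the graph has no such clique, we never answer yes. The finitely many remaining values of $N$ can be treated by enumeration. This contradicts Assumption 1. ∎

### 5.4. Proof of Corollary 1

Given $X\beta$, simulate $Y$, compute $\widehat\beta$ and round its coordinates to the nearest integers. Theorem 1, applied to this algorithm, gives the first assertion. The simulation error accounts for the additional $1/n$.

For the second assertion, we use the bound $\mathbb E\|X(\widetilde\beta-\beta)\|^2\le Ck\log p$, which holds for any design (Raskutti, Wainwright and Yu, 2011), together with (4) for $s=2k$. ∎

### 5.5. Proof of Proposition 1

We may assume that $|u|_1=1$. Draw $j_1,\dots,j_s$ independently with $\mathbb P(j_i=j)=|u_j|$, and put $\widetilde u=s^{-1}\sum_i\operatorname{sign}(u_{j_i})e_{j_i}$, where $(e_j)$ is the canonical basis. This vector has at most $s$ non-zero coordinates and its mean is $u$. Hence
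$$n\phi(s)\|u\|^2\le n\phi(s)\,\mathbb E\|\widetilde u\|^2\le\mathbb E\|X\widetilde u\|^2\le\|Xu\|^2+n/s.$$

If $Xx=X\beta$ and $|x|_1\le|\beta|_1$, then $u=x-\beta$ satisfies $|u|_1\le2\sqrt k\,\|u\|$. It follows that $0\ge(\phi(s)-4k/s)\|u\|^2$, and so $u=0$. ∎

### 5.6. Proof of Theorem 2

We turn the selection procedure into an algorithm $\mathcal A$ that tries to recover a vector $\beta_0\in\{0,1\}^p$ from $(X,X\beta_0,k)$.

For each power of two $r\in[n^{-1/2},n^{1/2}]$, the algorithm simulates $Y$ with mean $(r/k)X\beta_0$ and computes $\widehat{\mathcal M}$. For each $m\in\widehat{\mathcal M}$, it computes a vector $x_m$ supported in $m$ such that $Xx_m=\Pi_mX\beta_0$, and rounds its coordinates to the nearest integers. If the result is a $0$–$1$ vector with $k$ ones and with image $X\beta_0$, the algorithm returns it. All this takes polynomial time.

Apply Theorem 1 to $\mathcal A$, with $\gamma/2$ in place of $\gamma$. We obtain $L_0=(\log n)^{B_0}$ and instances $(X,\beta_0)$. Let $m^*$ be the support of $\beta_0$. For large $n$, (4) shows that any vector returned by $\mathcal A$ equals $\beta_0$. Therefore, for each $r$, with probability at least $1-2/n$ under the true law of $Y$,
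$$|x_m-\beta_0|_1\ge1/2\qquad\text{for all }m\in\widehat{\mathcal M}.$$

We work on this event. If $|m|\le n^{1-\gamma}$, then $|m|+k\le n^{1-\gamma/2}$ for large $n$, and (4) gives
$$\|f-\Pi_mf\|^2=\frac{r^2}{k^2}\,\|X(\beta_0-x_m)\|^2\ge\frac{r^2n}{4k^2L_0(|m|+k)}\ge\frac{r^2n}{4L_0^4(1+|m|)}.$$
This proves (6) with $B=4B_0+1$.

To prove (7), it suffices to consider the models with $|m|\le n^{1-\gamma}$ and $|m|<r\sqrt n/L$. Since $r\sqrt n\ge1$ and $L\ge2$, these satisfy $1+|m|\le r\sqrt n$. Inequality (6) then gives $R(m)\ge r\sqrt n/L$. ∎

### 5.7. Proof of Proposition 2

Let $F(x)=\|Y-Xx\|^2$ and $x_0=0$. Set
$$x_{j+1}=(1-\alpha_j)x_j+\alpha_jv_j,\qquad\alpha_j=\frac2{j+2},$$
where $v_j$ is a vertex of the $\ell_1$ ball of radius $r$ that minimizes $\langle\nabla F(x_j),\cdot\rangle$. By convexity, and since $\|X(v_j-x_j)\|^2\le4r^2n$,
$$F(x_{j+1})-F(\beta)\le(1-\alpha_j)\big(F(x_j)-F(\beta)\big)+4\alpha_j^2r^2n.$$
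By induction, $F(x_s)-F(\beta)\le16r^2n/(s+2)$. Expanding the squares, we get
$$\|Xx_s-f\|^2\le16r^2n/s+4r\max_j|\langle X_j,\varepsilon\rangle|.$$
The expectation of the maximum is at most $\sigma\sqrt{2n\log(2p)}$. It remains to take for $\widehat m$ the support of $x_s$. ∎

### 5.8. Proof of Theorem 3

Suppose that such an algorithm exists. Given $(X,X\beta,k)$, let $\lambda=\lceil n^{1/4}\rceil$ and run it on
$$M=\begin{pmatrix}X\\ \lambda I_p\end{pmatrix},\qquad b=\begin{pmatrix}X\beta\\0\end{pmatrix}.$$
Then round its output $x$ to the nearest integer vector. We apply Theorem 1 to the resulting algorithm, with $\gamma=\nu/4$.

On the instances provided by the theorem, (i) gives $\kappa(M)\le2n^{1/2+\nu/4}$. With probability at least $2/3$, we therefore have both
$$|x-\beta|_0\le(2C+1)L\,n^{1/2-\nu/4}$$
and
$$\|X(x-\beta)\|^2\le\|M\beta-b\|^2+1=\lambda^2k+1\le5L\sqrt n.$$
For large $n$, inequality (4) applies and yields
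$$|x-\beta|_1^2\le5(2C+1)L^3n^{-\nu/4}<1/4.$$
The rounded vector thus equals $\beta$ with probability at least $2/3$, which contradicts (iii). ∎

## References

Arora, S., Babai, L., Stern, J. and Sweedyk, Z. (1997). The hardness of approximate optima in lattices, codes, and systems of linear equations. *J. Comput. System Sci.* 54.

Axiotis, K. and Sviridenko, M. (2021). Sparse convex optimization via adaptively regularized hard thresholding. *J. Mach. Learn. Res.* 22.

Baraud, Y., Giraud, C. and Huet, S. (2010). Estimator selection in the Gaussian setting. arXiv preprint, July 2010.

Barron, A., Cohen, A., Dahmen, W. and DeVore, R. (2008). Approximation and learning by greedy algorithms. *Ann. Statist.* 36.

Berinde, R., Gilbert, A., Indyk, P., Karloff, H. and Strauss, M. (2008). Combining geometry and combinatorics: a unified approach to sparse signal recovery. *Allerton Conference.*

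Bhattacharyya, A., Bonnet, É., Egri, L., Ghoshal, S., Karthik C. S., Lin, B., Manurangsi, P. and Marx, D. (2021). Parameterized intractability of even set and shortest vector problem. *J. ACM* 68.

Bickel, P., Ritov, Y. and Tsybakov, A. (2009). Simultaneous analysis of Lasso and Dantzig selector. *Ann. Statist.* 37.

Birgé, L. and Massart, P. (2001). Gaussian model selection. *J. Eur. Math. Soc.* 3.

Buhai, R.-D., Ding, J. and Tiegel, S. (2024). Computational-statistical gaps for improper learning in sparse linear regression. *COLT.*

Chen, J., Huang, X., Kanj, I. and Xia, G. (2006). Strong computational lower bounds via parameterized complexity. *J. Comput. System Sci.* 72.

Cheraghchi, M. (2009). Capacity achieving codes from randomness conductors. *ISIT.*

Dalalyan, A., Hebiri, M. and Lederer, J. (2017). On the prediction performance of the Lasso. *Bernoulli* 23.

Foster, D., Karloff, H. and Thaler, J. (2015). Variable selection is hard. *COLT.*

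Foygel, R. and Srebro, N. (2011). Fast-rate and optimistic-rate error bounds for L1-regularized regression. arXiv preprint.

Frank, M. and Wolfe, P. (1956). An algorithm for quadratic programming. *Naval Res. Logist. Quart.* 3.

Gupta, R., Lin, B. and Zheng, X. (2026). Tight lower bound for approximating parametrized maximum likelihood decoding under ETH. arXiv:2605.08797.

Gupte, A., Vafa, N. and Vaikuntanathan, V. (2024). Sparse linear regression and lattice problems. *TCC.*

Guruswami, V., Umans, C. and Vadhan, S. (2009). Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes. *J. ACM* 56.

Hair, I. and Sahai, A. (2026). Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869.

Kelner, J., Koehler, F., Meka, R. and Rohatgi, D. (2024). Lasso with latents: efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409.

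Lecué, G. and Mendelson, S. (2017). Sparse recovery under weak moment assumptions. *J. Eur. Math. Soc.* 19.

Li, S., Lin, B. and Liu, Y. (2024). Improved lower bounds for approximating parameterized nearest codeword and related problems under ETH. arXiv:2402.09825.

Lin, H., Mirrokni, V. and Woodruff, D. (2026). The condition-number barrier in sparse least squares. arXiv:2608.02588.

Meinshausen, N. and Yu, B. (2009). Lasso-type recovery of sparse representations for high-dimensional data. *Ann. Statist.* 37.

Natarajan, B. (1995). Sparse approximate solutions to linear systems. *SIAM J. Comput.* 24.

Oliveira, R. (2016). The lower tail of random quadratic forms with applications to ordinary least squares. *Probab. Theory Related Fields* 166.

Raskutti, G., Wainwright, M. and Yu, B. (2011). Minimax rates of estimation for high-dimensional linear regression over $\ell_q$-balls. *IEEE Trans. Inform. Theory* 57.

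Song, Z. (2026). Hardness of Euclidean closest vector within $n^{1/2-\epsilon}$ and binary nearest codeword within $n^{1-\epsilon}$. Preprint.

Valiant, L. and Vazirani, V. (1986). NP is as easy as detecting unique solutions. *Theoret. Comput. Sci.* 47.

Zhang, Y., Wainwright, M. and Jordan, M. (2014). Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. *COLT.*

Zhang, Y., Wainwright, M. and Jordan, M. (2017). Optimal prediction for sparse linear models? Lower bounds for coordinate-separable M-estimators. *Electron. J. Stat.* 11.
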